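\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\tEE}{\widetilde{\mathbb{E}}}
\newcommand{\SOS}{\mathrm{SOS}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sW}{\mathcal{W}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rank}{rank}

\title{A sum-of-squares lower bound of $p^{1/4-o(1)}$ at every fixed degree\\ for the clique number of the Paley graph}
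\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the degree $2d$ sum-of-squares (SOS) relaxation of the clique number of the Paley graph on $p$ vertices has value at least $p^{1/4}\exp(-O(d(\log p)^{2/3}))$. This is $p^{1/4-o(1)}$ at every fixed degree, and at every degree $o((\log p)^{1/3})$. Kunisky and Yu (2022) proved a polynomial lower bound, with exponent $1/3$, for degree 4 only.
Our main tool is a character sum estimate valid for all connected graphs. If $H$ is connected and has $n$ vertices, then its signed count in the Paley graph is $O_n(p^{(3n+1)/4})$. This exponent is attained for arbitrarily large $n$. The estimate yields norm bounds for graph matrices of the Paley graph, which replace the random graph bounds that are known to fail there. We do not determine whether the SOS value is $p^{1/2-o(1)}$ at every fixed degree.
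\end{abstract}

\section{Introduction}

\subsection{Certifying Clique Bounds in Random Graphs}

The sum-of-squares hierarchy assigns to a graph $G$ a decreasing sequence of upper bounds $\SOS_2(G)\ge \SOS_4(G)\ge\cdots$ on its clique number $\omega(G)$. The first is the Lov\'asz number of the complement of $G$.

For the random graph $\mathcal G(n,\frac12)$, whose clique number is logarithmic, these bounds are far from the truth. Polynomial lower bounds on their values were proved in \cite{MPW,DM}, using pseudomoments that go back to Feige and Krauthgamer \cite{FK}. The exponent $1/2$ was reached at degree 4 in \cite{HKP,RS}, and at every fixed degree by Barak, Hopkins, Kelner, Kothari, Moitra, and Potechin \cite{BHK}. The last work introduced \emph{pseudocalibration}. Its analysis needs norm bounds for \emph{graph matrices} \cite{AMP} of arbitrarily complicated shapes, and these bounds come from the independence of the edges.

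\subsection{Paley Graphs and Derandomization}

Let $q\equiv1\pmod 4$ be a prime power and let $\chi$ be the quadratic character of $\FF_q$. The Paley graph $G_q$ joins $x,y\in\FF_q$ when $\chi(x-y)=1$. For primes $p$, it is conjectured that $\omega(G_p)$ is polylogarithmic. The classical bound $\omega(G_p)\le\SOS_2(G_p)=\sqrt p$ was improved by a constant factor by Hanson and Petridis \cite{HP}, and to $O(p^{2/5})$ in a recent preprint of Cochrane \cite{Coc}. Both use the polynomial method. How much convex relaxations can prove is a separate question; see \cite{Ban} for a discussion.

The work closest to ours is that of Kunisky and Yu \cite{KY}, who proved
\begin{equation}\label{eq:KY}
\SOS_4(G_p)=\Omega(p^{1/3}).
\end{equation}
Their proof estimates a finite list of graph matrices one at a time. They also found a shape on four vertices for which the norm bound of \cite{AMP} is false in $G_p$, so the analysis of \cite{BHK} does not carry over. The bound \eqref{eq:KY} leaves open that for every $\varepsilon>0$ some fixed degree of SOS certifies $\omega(G_p)\le p^{\varepsilon}$.

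\subsection{Our Contributions}

We extend the polynomial lower bound to all degrees, with an exponent that does not depend on the degree.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every prime power $q\equiv 1\pmod 4$ and every $d\ge1$,
\[
\SOS_{2d}(G_q)\ \ge\ q^{1/4}\exp\big(-Cd(\log q)^{2/3}\big).
\]
In particular, $\SOS_{2d}(G_q)\ge q^{1/4-o(1)}$ whenever $d=o((\log q)^{1/3})$.
\end{theorem}

The only arithmetic input is the following estimate, which we use in the rooted form stated as Theorem~\ref{thm:rooted}.

\begin{theorem}\label{thm:count}
For every connected graph $H$ on $\{1,\dots,n\}$,
\[
\Bigg|\sum_{\substack{x_1,\dots,x_n\in\FF_q\\ \text{distinct}}}\ \prod_{ij\in E(H)}\chi(x_i-x_j)\Bigg|\ \le\ (2n^2)^n\,q^{(3n+1)/4}.
\]
\end{theorem}

Related character sums, such as sums of Gauss sums over function fields, have been bounded through vanishing theorems for the homology of braid groups \cite{ES,Ma}. Our argument instead sums one variable at a time and tracks the sheaves that arise.

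One would like to have the exponent $1/2$ in Theorem~\ref{thm:main}, matching $\SOS_2$. We do not prove this, and at degree 4 the bound \eqref{eq:KY} remains stronger than ours. In Section~\ref{sec:opt} we show that the exponent in Theorem~\ref{thm:count} is attained by arbitrarily large graphs. Hence $1/4$ cannot be improved by a better estimate of this kind.

\section{Preliminaries and Proof Overview}

\subsection{Notations}

We write $[n]=\{1,\dots,n\}$, $x^S=\prod_{i\in S}x_i$, and
\[
\theta=q^{-1/4}.
\]
Graphs are simple, a single vertex counts as a path, and disjoint paths are vertex-disjoint. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm.

A \emph{rooted graph} is a graph $H$ whose vertices are divided into \emph{roots} $R$ and \emph{internal vertices} $Z$. We write $c(H)$ for the number of components that contain no root. For $\varphi:V(H)\to\FF_q$, put $\chi_H(\varphi)=\prod_{uv\in E(H)}\chi(\varphi(u)-\varphi(v))$. For injective $x:R\to\FF_q$, put
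\[
t_H(x)=q^{-|Z|}\sum_{\varphi\text{ injective},\ \varphi|_R=x}\chi_H(\varphi).
\]

Let $\pi$ be a partition of $V(H)$ into independent sets. The \emph{quotient} $H/\pi$ has the blocks of $\pi$ as vertices. Two blocks are adjacent if an odd number of edges join them, and a block is a root if it contains one. We write $\iota(\pi)=|V(H)|-|V(H/\pi)|$. If $\varphi$ is constant on blocks and separates different blocks, then $\chi_H(\varphi)=\chi_{H/\pi}(\varphi)$.

\subsection{Problem Setup}

\begin{definition}[SOS relaxation]
A \emph{degree $2d$ pseudoexpectation} for $G$ is a linear functional $\tEE$ on real polynomials of degree at most $2d$ in $(x_i)_{i\in V(G)}$, taken modulo $x_i^2=x_i$, with the following properties: $\tEE[1]=1$; $\tEE[x^S]=0$ unless $S$ is a clique; and $\tEE[P^2]\ge0$ whenever $\deg P\le d$. The maximum of $\sum_i\tEE[x_i]$ over these functionals is $\SOS_{2d}(G)$.
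\end{definition}

Theorem~\ref{thm:count} is the case $R=\varnothing$, $c(H)=1$ of the next statement.

\begin{theorem}\label{thm:rooted}
For every rooted graph $H$ on $n$ vertices and every injective $x:R\to\FF_q$,
\[
|t_H(x)|\le(2n^2)^{|Z|}\,\theta^{|Z|-c(H)}.
\]
\end{theorem}

\subsection{Proof Overview}

\begin{enumerate}
\item \textbf{Weighted pseudomoments.} We take the sum over graphs used in pseudocalibration \cite{BHK}. We weight each graph by its expected homomorphism count into a small random weighted graph.
\item \textbf{Factorization.} As in \cite{BHK}, we cut each shape at minimum vertex separators. Theorem~\ref{thm:rooted} and the trace power method show that nontrivial middle parts have small norm.
\item \textbf{Strict positivity.} The main term is a sum of squares, by the reflection positivity of homomorphism counts \cite{FLS}. The random weights make it dominate every error term separately. This lets us avoid the recursive factorization of \cite{BHK}.
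\item \textbf{Character sums.} We prove Theorem~\ref{thm:rooted} by summing along a depth-first search forest. Each summation either saves a factor of at least $q^{1/2}$ or saves nothing. An invariant of the intermediate sheaves shows that the average saving is at least $q^{1/4}$.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:main}}

For a large absolute constant $C_0$, set
\[
T=\lceil(\log q)^{1/3}\rceil,\qquad \delta=\exp(-C_0dT^2),\qquad \rho=\delta\theta^3 .
\]
We may assume $d\le T/8$, since otherwise the claimed bound is at most $1$ once $C\ge2$. In particular $T\ge8$. The letter $\Lambda$ denotes a quantity $\exp(O(T^2))$ that may change from line to line. Its implied constant is absolute and does not depend on $C_0$.

\subsection{The Pseudomoments}

Let $\sT$ and $\sN$ be disjoint sets of $T$ colors each. Attach a number $z_i$ to each color, and a number $y_{ij}=y_{ji}$ to each pair of colors, allowing $i=j$. Set $y_{ij}=1$ when $i,j\in\sT$. All the other numbers are independent and uniform on $[0,\frac12]$. The \emph{weight} of a rooted graph is
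\[
w(H)=\EE\sum_{\substack{\kappa:V(H)\to\sT\cup\sN\\ \kappa(R)\subseteq\sT}}\ \prod_{v\in V(H)}z_{\kappa(v)}\prod_{uv\in E(H)}y_{\kappa(u)\kappa(v)} .
\]
Thus $0\le w(H)\le T^{|V(H)|}$. For $S\subseteq\FF_q$ with $|S|\le2d$, define
\begin{equation}\label{eq:moments}
\tEE[x^S]=\rho^{|S|}\sum_{j=0}^{T-|S|}\frac{(\rho q)^j}{j!}\sum_H w(H)\,t_H(\mathrm{id}_S).
\end{equation}
Here $H$ ranges over the graphs with roots $S$, internal vertices $[j]$, and $c(H)=0$.

\begin{theorem}\label{thm:restated}
If $C_0$ is large enough, then \eqref{eq:moments} defines a degree $2d$ pseudoexpectation for $G_q$, and $\tEE[x_i]\ge\rho$ for every $i$.
\end{theorem}

Since $\rho q=\delta q^{1/4}$, this implies Theorem~\ref{thm:main}.

Every requirement except positivity is quick to check. For $S=\varnothing$ only the empty graph appears, so $\tEE[1]=1$. Neither $w(H)$ nor $c(H)$ depends on the edges between roots. Summing over those edges gives the factor $\prod_{\{a,b\}\subseteq S}(1+\chi(a-b))$, which vanishes unless $S$ is a clique. Finally, Theorem~\ref{thm:rooted} gives $(\rho q)^j|t_H|\le\Lambda\delta^j$, so $\tEE[x_i]\ge\rho(T/4-\Lambda\delta)\ge\rho$.

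\subsection{Shapes and Graph Matrices}

A \emph{shape} $\alpha$ is a graph with two distinguished vertex sets $A$ and $B$, its \emph{ends}, which may overlap. We regard it as rooted at $A\cup B$. The transpose $\alpha^\top$ exchanges the ends. A \emph{separator} is a vertex set that meets every path from $A$ to $B$.

\begin{definition}[Normalized graph matrix]
The matrix $N_\alpha$ has rows indexed by injections $x:A\to\FF_q$, columns indexed by injections $x':B\to\FF_q$, and entries
\[
N_\alpha(x,x')=\theta^{c(\alpha)}\rho^{|V(\alpha)|-(|A|+|B|)/2}\sum_{\substack{\varphi\text{ injective}\\ \varphi|_A=x,\ \varphi|_B=x'}}\chi_\alpha(\varphi).
\]
\end{definition}

\begin{definition}[Left and middle shapes]
A shape is \emph{left} if $B$ is its unique minimum separator, $B$ spans no edge, and each vertex outside $B$ is joined to $A$ by a path avoiding $B$. A shape is \emph{middle}, of \emph{width} $s$, if $|A|=|B|=s$ and there are $s$ disjoint paths from $A$ to $B$.
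\end{definition}

Let $\sigma,\sigma'$ be left shapes and $\tau$ a middle shape, with $B_\sigma=A_\tau$ and $B_{\sigma'}=B_\tau$. Gluing along these sets gives a shape $\sigma\circ\tau\circ\sigma'^\top$ with ends $A_\sigma$ and $A_{\sigma'}$. A shape is \emph{split} if it has such an expression with $V(\tau)=A_\tau=B_\tau$. The following is a version of the factorization in \cite{BHK}.

\begin{proposition}\label{prop:factor}
Every shape $\alpha$ can be written as $\sigma\circ\tau\circ\sigma'^\top$. If $\alpha$ is split, then it has only one such expression with $V(\tau)=A_\tau=B_\tau$.
\end{proposition}

\begin{proof}
Choose a minimum separator $S$ for which the set $V_L$ of vertices reachable from $A$ avoiding $S$ is smallest. Let $\sigma$ be the graph induced on $V_L\cup S$, without the edges inside $S$, with ends $A$ and $S$. Any separator $X$ of $\sigma$ separates $\alpha$. If $|X|\le|S|$ and $X\ne S$, then $X$ meets $V_L$, and the set reachable from $A$ avoiding $X$ lies in $V_L\setminus X$. This contradicts the choice of $S$, so $\sigma$ is left.

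Now give $\alpha-V_L$ the ends $S$ and $B$. Its separators also separate $\alpha$, so their minimum size is $|S|$. Repeating the construction from the other end removes a left shape $\sigma'$. What remains is middle, by Menger's theorem.

For uniqueness, suppose $V(\tau)=A_\tau=B_\tau=S$, and let $X$ be a separator of $\alpha$ with $|X|\le|S|$. Let $S_1$ and $S_2$ be the sets of vertices of $S\setminus X$ reachable from $A$ and from $B$, respectively, avoiding $X$. They are disjoint. The sets $(X\cap V(\sigma))\cup S_1$ and $(X\cap V(\sigma'))\cup S_2$ separate $\sigma$ and $\sigma'$, and their sizes add up to at most $|X|+|S|$. So both equal $S$, and $X=S$. Thus $\alpha$ determines $S$. It then determines $V(\sigma)\setminus S$ as the set reachable from $A$ avoiding $S$, and likewise $V(\sigma')\setminus S$.
\end{proof}

In a product of graph matrices, vertices of different factors can take the same value. Edges may then cancel and create components without roots. We bound their number as follows.

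\begin{proposition}\label{prop:quotient}
Let the vertices of a rooted graph $H$ be covered by sets, called pieces, so that each edge lies within a piece. Suppose that some family of disjoint paths, each ending at a root, covers all internal vertices that lie in more than one piece. If no block of $\pi$ contains two vertices of the same piece, then
\[
c(H/\pi)\le c(H)+3\iota(\pi).
\]
\end{proposition}

\begin{proof}
Call a vertex \emph{merged} if its block is not a singleton. There are at most $2\iota(\pi)$ merged vertices, and they lie in at most $\iota(\pi)$ components of $H/\pi$. Let $K$ be a rootless component of $H/\pi$ that has no merged vertex and is not a component of $H$. It suffices to show that there are at most $2\iota(\pi)$ such $K$.

Some edge at some $u\in K$ has cancelled, so $u$ has two neighbors in one block. No piece contains both of them. Hence $u$ lies in two pieces, and so on one of the paths. Follow that path toward its root. The first vertex outside $K$ is merged, since otherwise the edge leading to it would survive in $H/\pi$. This merged vertex determines its predecessor on the path, and hence determines $K$.
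\end{proof}

\begin{proposition}\label{prop:product}
If $\alpha=\sigma\circ\tau\circ\sigma'^\top$, then
\[
N_\sigma N_\tau N_{\sigma'}^\top=N_\alpha+\sum_{\pi}\gamma_\pi N_{\alpha/\pi},\qquad 0\le\gamma_\pi\le\delta,
\]
where $\pi$ ranges over the partitions with $\iota(\pi)\ge1$ that merge no two vertices of the same factor.
\end{proposition}

\begin{proof}
The product is a sum over maps $V(\alpha)\to\FF_q$ that are injective on each factor. Group these maps by their partition into fibers. By Menger's theorem, $\alpha$ has disjoint paths from $A$ to $B$ that cover $A_\tau\cup B_\tau$. Hence $c(\alpha)=c(\tau)$, while $c(\sigma)=c(\sigma')=0$. The coefficient of $N_{\alpha/\pi}$ is therefore $\rho^{\iota(\pi)}\theta^{c(\alpha)-c(\alpha/\pi)}$. By Proposition~\ref{prop:quotient}, it is at most $(\rho\theta^{-3})^{\iota(\pi)}=\delta^{\iota(\pi)}$.
\end{proof}

\subsection{Graph Matrix Norm Bounds}

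\begin{proposition}\label{prop:norm}
If $\tau$ is a middle shape of width $s$ with $h\le T$ vertices, then $\|N_\tau\|\le\Lambda\delta^{h-s}$.
\end{proposition}

\begin{proof}
Edges inside $A$ or inside $B$ only multiply $N_\tau$ by diagonal sign matrices, and the $s$ disjoint paths do not use them. So we delete these edges.

Let $m=\lceil\log q\rceil\ge2$. Glue $2m$ alternating copies of $\tau$ and $\tau^\top$ in a cycle, and root the resulting graph $H$ at the first copy of $A$. It has $n\le2mh$ vertices, of which $|Z|\le2m(h-s)$ are internal. The vertices of $A\cap B$ become roots. Each of the other paths of $\tau$ closes up into a cycle through exactly one root. These cycles are disjoint and cover all internal vertices shared by two copies. Thus $c(H)=2m\,c(\tau)$, and Proposition~\ref{prop:quotient} applies with the copies as pieces.

Expanding the trace and grouping maps by their fibers gives
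\[
\tr\big((N_\tau N_\tau^\top)^m\big)=\theta^{c(H)}\rho^{2m(h-s)}\sum_{x}\sum_\pi q^{|Z|-\iota(\pi)}\,t_{H/\pi}(x),
\]
where $x$ ranges over injections $A\to\FF_q$ and $\pi$ merges no two vertices of one copy. Write $\iota=\iota(\pi)$. By Theorem~\ref{thm:rooted} and Proposition~\ref{prop:quotient},
\[
\theta^{c(H)}q^{|Z|-\iota}\,|t_{H/\pi}(x)|\le(2n^2)^n\,\theta^{-4|Z|+4\iota}\,\theta^{|Z|-\iota-3\iota}=(2n^2)^n\,\theta^{-3|Z|}.
\]
There are at most $q^s$ choices of $x$ and at most $n^n$ partitions. So the trace is at most $q^s(2n^3)^n\delta^{2m(h-s)}$. Take the $2m$th root, and use $\log q\le m\le T^3$.
\end{proof}

\subsection{Isolating the Main Term}

Fix a polynomial $P$ of degree at most $d$. Monomials that are not cliques do not affect $\tEE[P^2]$. So we may write
\[
P=\sum_{|S|\le d}\rho^{-|S|/2}f(S)\,x^S,
\]
with $f$ supported on cliques. From now on, both ends of every shape have at most $d$ vertices. We also view $f$ as a vector indexed by injections, through their images, and we write $[\alpha]=f^\top N_\alpha f$. A graph on $n$ elements of $\FF_q$ can be labeled by $[n]$ in $n!$ ways, so \eqref{eq:moments} gives
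\begin{equation}\label{eq:expand}
\tEE[P^2]=\sum_{n\le T}\frac1{n!}\sum_{\substack{V(\alpha)=[n]\\ c(\alpha)=0}}w(\alpha)\,[\alpha].
\end{equation}

For $s\le d$, let $\sL_s$ be the set of left shapes $\sigma$ with $B_\sigma=[s]$ and vertex set $[s+j_\sigma]$, where $s+j_\sigma\le T$. Put
\[
g_\sigma=N_\sigma^\top f,\qquad D=\max_{s\le d}\ \max_{\sigma\in\sL_s}\|g_\sigma\|^2 .
\]
We identify a graph $E$ on $[s]$ with the middle shape whose ends both equal $[s]$. The main term is
\[
Q=\sum_{s\le d}\ \sum_{\sigma,\sigma'\in\sL_s}\ \sum_{E}\frac{w(\sigma\circ E\circ\sigma'^\top)}{s!\,j_\sigma!\,j_{\sigma'}!}\ g_\sigma^\top N_E\,g_{\sigma'} .
\]

\begin{proposition}\label{prop:error}
$|\tEE[P^2]-Q|\le\Lambda\delta D$.
\end{proposition}

\begin{proof}
First let $\alpha$ have more than $T$ and at most $2T$ vertices. Put $e=|A\cup B|-(|A|+|B|)/2$, so that $0\le e\le d$. The left shapes with $V=A=B$ have $g_\sigma=f$. Hence the Cauchy--Schwarz inequality gives
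\[
\sum_{x:A\cup B\to\FF_q\text{ injective}}|f(x(A))\,f(x(B))|\le q^eD.
\]
The shape has at least $1+T/2$ internal vertices, and $\delta^{T/2}\le q^{-C_0d/2}$. Theorem~\ref{thm:rooted} therefore gives
\begin{equation}\label{eq:large}
|[\alpha]|\le\Lambda\,\delta^{1+T/2}(\rho q)^eD\le\Lambda\,\delta^{1+T/2}q^{d/4}D\le\Lambda\delta D.
\end{equation}

Let $\mu$ be the maximum of $|[\alpha]|$ over all shapes with at most $2T$ vertices, including those with $c(\alpha)>0$. For any such shape $\alpha=\sigma\circ\tau\circ\sigma'^\top$, Proposition~\ref{prop:product} gives
\begin{equation}\label{eq:approx}
\big|[\alpha]-g_\sigma^\top N_\tau\,g_{\sigma'}\big|\le\Lambda\delta\mu .
\end{equation}
If $\alpha$ has at most $T$ vertices, then $\sigma$ and $\sigma'$ lie in $\sL_s$ up to relabeling, so $|g_\sigma^\top N_\tau g_{\sigma'}|\le\Lambda D$ by Proposition~\ref{prop:norm}. Together with \eqref{eq:large}, this shows $\mu\le\Lambda D+\Lambda\delta\mu$. For large $C_0$ we get $\mu\le\Lambda D$, so the error in \eqref{eq:approx} is at most $\Lambda\delta D$.

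Now compare \eqref{eq:expand} with $Q$. Each has at most $\Lambda$ terms, with coefficients at most $\Lambda$. If $\alpha$ is not split, then its middle shape has more than $s$ vertices, and $|[\alpha]|\le\Lambda\delta D$ by Proposition~\ref{prop:norm} and \eqref{eq:approx}.

By Proposition~\ref{prop:factor}, a split shape on $[n]$ corresponds to exactly one triple $(\sigma,E,\sigma')$ together with one division of $[n]$ into sets of sizes $s,j_\sigma,j_{\sigma'}$, each labeled in increasing order. There are $n!/(s!\,j_\sigma!\,j_{\sigma'}!)$ such divisions. By \eqref{eq:approx}, the split shapes thus give, up to $\Lambda\delta D$, the terms of $Q$ with $s+j_\sigma+j_{\sigma'}\le T$. The other terms of $Q$ are at most $\Lambda\delta D$ in absolute value, by \eqref{eq:large} and \eqref{eq:approx}.
\end{proof}

\subsection{Final Steps}

\begin{proposition}\label{prop:positive}
$Q\ge\Lambda^{-d}D$.
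\end{proposition}

\begin{proof}
For $\kappa:[s]\to\sT\cup\sN$ and $\sigma\in\sL_s$, define a polynomial in the random weights by
\[
w_\sigma^\kappa=\sum_{\hat\kappa}\ \prod_{v\in V(\sigma)\setminus[s]}z_{\hat\kappa(v)}\prod_{uv\in E(\sigma)}y_{\hat\kappa(u)\hat\kappa(v)},
\]
where $\hat\kappa$ ranges over the extensions of $\kappa$ to $V(\sigma)$ with $\hat\kappa(A_\sigma)\subseteq\sT$. For injective $x:[s]\to\FF_q$, put
\[
G_{\kappa,x}=\sum_{\sigma\in\sL_s}\frac{w_\sigma^\kappa}{j_\sigma!}\,g_\sigma(x).
\]
Summing over $E$ in the definition of $Q$ gives
\begin{equation}\label{eq:squares}
Q=\sum_{s\le d}\frac1{s!}\sum_{\kappa,x}\EE\Bigg[\prod_{i\in[s]}z_{\kappa(i)}\prod_{i<j}\Big(1+y_{\kappa(i)\kappa(j)}\chi(x_i-x_j)\Big)\,G_{\kappa,x}^2\Bigg].
\end{equation}
Every term is nonnegative.

If $F$ is a polynomial of degree $O(T^2)$ in the $O(T^2)$ random weights, then each coefficient of $F$ has absolute value at most $\Lambda(\EE F^2)^{1/2}$. To see this, expand $F$ in the orthonormal basis of products of Legendre polynomials for $[0,\frac12]$. At most $\Lambda$ basis elements occur, and each has coefficients at most $\Lambda$ in absolute value.

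Fix $\sigma\in\sL_s$. Choose an injective coloring $\hat\kappa$ of $V(\sigma)$ that sends $A_\sigma$ into $\sT$ and all other vertices into $\sN$. Let $\kappa$ be its restriction to $[s]$. Let $\mathfrak m$ be the monomial that $\hat\kappa$ contributes to $w_\sigma^\kappa$, and let $b(x)$ be the coefficient of $\mathfrak m$ in $G_{\kappa,x}$.

Let $\Omega$ be the set of $x$ for which $x(A_\sigma\cap[s])$ is a clique. The vector $g_\sigma$ vanishes outside $\Omega$. On $\Omega$, each factor $1+y_{\kappa(i)\kappa(j)}\chi(x_i-x_j)$ is at least $\frac12$. Using $z_i\ge z_i^2$ and applying the coefficient bound to $G_{\kappa,x}\prod_iz_{\kappa(i)}$, we deduce from \eqref{eq:squares} that
\[
\sum_{x\in\Omega}b(x)^2\le\Lambda Q.
\]

Suppose that $\mathfrak m$ occurs in $w_{\sigma'}^\kappa$. Its $z$-variables show that the responsible coloring is a bijection from $V(\sigma')$ to $\hat\kappa(V(\sigma))$. Use it to identify $V(\sigma')$ with $V(\sigma)$, fixing $[s]$. Then $A_{\sigma'}\subseteq A_\sigma$. The $y$-variables show that the two graphs agree except possibly on edges inside $A_\sigma$. If $A_{\sigma'}=A_\sigma$, then $g_{\sigma'}=g_\sigma$, because $f$ is supported on cliques. Consequently
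\[
b=\gamma\,g_\sigma+\sum_{\sigma'\in\sL_s,\ |A_{\sigma'}|<|A_\sigma|}\gamma_{\sigma'}\,g_{\sigma'},\qquad \gamma\ge\frac1{T!},\quad 0\le\gamma_{\sigma'}\le1 .
\]
Taking norms on $\Omega$ gives
\[
\|g_\sigma\|\le\Lambda\Big(\sqrt Q+\max_{|A_{\sigma'}|<|A_\sigma|}\|g_{\sigma'}\|\Big),
\]
where an empty maximum is zero. Induction on $|A_\sigma|\le d$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:restated}]
By Propositions~\ref{prop:error} and~\ref{prop:positive}, $\tEE[P^2]\ge(\Lambda^{-d}-\Lambda\delta)D$. Since $\delta=\exp(-C_0dT^2)$, this is nonnegative once $C_0$ is large enough.
\end{proof}

\section{Proof of the Character Sum Estimate}

It remains to prove Theorem~\ref{thm:rooted}. In this section, weights are weights in the sense of Deligne.

\subsection{Tools from \'Etale Cohomology}

We use $\ell$-adic sheaves with $\ell=2$, and fix an isomorphism $\overline{\mathbb Q}_2\cong\mathbb C$. We write $L(g)$ for the quadratic Kummer sheaf of a function $g$; its trace function is $\chi(g)$. Let $U_R\subseteq\Aff^R$ be the variety of tuples with distinct coordinates. A \emph{representation over $R$} is a continuous finite-dimensional $\ell$-adic representation of the absolute Galois group of $K_R=\overline\FF_q(x_r:r\in R)$. The generic stalk of a sheaf on $U_R$ is an example. A \emph{constituent} is an irreducible subquotient.

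Let $R\ne\varnothing$ and $v\notin R$, and let $W$ be a representation over $R\cup\{v\}$. We can view $W$ as living on the line over $K_R$ with coordinate $x_v$. Let $\Gamma$ be the absolute Galois group of $\overline{K_R}(x_v)$. For $r\in R\cup\{\infty\}$, let $I_r$ be the inertia group at $x_v=x_r$, where $x_\infty=\infty$. Then the following are representations over $R$: the invariants $W^\Gamma$ and $W^{I_r}$, the coinvariants $W_\Gamma$, and the cohomology of the middle extension,
\[
H^1_{\rm par}(W)=H^1\big(\PP^1_{\overline{K_R}},j_*W\big).
\]

Call a lisse sheaf on $U_R/\FF_q$ \emph{admissible} if its geometric monodromy group is pro-$2$. Equivalently, the reduction of a stable lattice is geometrically an iterated extension of constant sheaves. The sheaves $L(x_r-x_{r'})$ are admissible, and the property passes to tensor products and subquotients. Since $q$ is odd, admissible sheaves are tame.

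\begin{proposition}[Summing one variable]\label{prop:one}
Let $\sW$ be an irreducible admissible sheaf on $U_{R\cup\{v\}}$, pure of integer weight $-s$, with generic stalk $W$. Let $\pr:U_{R\cup\{v\}}\to U_R$ be the projection, and let $\sW_i=R^i\pr_!\sW(1)$. Then $\sW_1$ and $\sW_2$ are admissible and mixed, their ranks add up to at most $(|R|+1)\rank\sW$, and their trace functions satisfy
\[
\frac1q\sum_{x_v\notin x(R)}\tr_{\sW}(x,x_v)=\tr_{\sW_2}(x)-\tr_{\sW_1}(x).
\]
Each constituent of $\sW_1$ or $\sW_2$ has weight $-s-e$ for an integer $e\ge0$. Its generic stalk is a subquotient of
\[
W^\Gamma\ \text{ if }e=0,\qquad H^1_{\rm par}(W)\ \text{ if }e=1,\qquad \bigoplus_{r\in R\cup\{\infty\}}W^{I_r}\ \text{ if }e\ge2 .
\]
\end{proposition}

\begin{proof}
The family $\pr$ is the affine line with $|R|$ disjoint sections removed, so the sheaves $R^i\pr_!\FF_2$ are constant. Long exact sequences then show that each $\sW_i$ is lisse and admissible. It vanishes unless $i\in\{1,2\}$, and the displayed identity is Grothendieck's trace formula. The generic stalk of $\sW_2$ is $W_\Gamma$. By tameness, $\rank\sW_1-\rank\sW_2=(|R|-1)\rank\sW$. This gives the bound on ranks.

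The sheaf $\sW_2$ has weight $-s$. By Clifford's theorem $W$ is semisimple under $\Gamma$, so $W_\Gamma\cong W^\Gamma$. The generic stalk of $\sW_1$ is an extension of $H^1_{\rm par}(W)$ by a quotient of $\bigoplus_rW^{I_r}$. After the Tate twist, the former has weight $-s-1$ and the latter has weights at most $-s-2$. These facts and mixedness are due to Deligne \cite[\S1.8, 3.2.3, 3.3.1]{Del}.
\end{proof}

We use two more standard tools. The first is the decomposition theorem \cite[5.3.8, 5.4.5]{BBD}. Over $\overline\FF_q$, the direct image of a pure complex under a proper map is a direct sum of shifts of simple perverse sheaves.

The second is the functor $\Psi$ of unipotent nearby cycles along a function $t$; see \cite[\S4]{Ill}. The shift $\Psi[-1]$ preserves perversity. The functor commutes with proper direct images, with tensoring by a sheaf that is lisse across $t=0$, and with external products in variables on which $t$ does not depend. If $j$ is the inclusion of $\{t\neq0\}$, then the restriction of $Rj_*j^*\mathcal K$ to $\{t=0\}$ is, up to shift, the cone of a nilpotent endomorphism of $\Psi\mathcal K$. So $\Psi\mathcal K=0$ whenever that restriction is zero.

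\subsection{Levels of Representations}

Let $H$ be a rooted graph, and put $\Delta_H=\prod_{uv\in E(H)}(x_u-x_v)$. Its sign will not matter. Let $\sI_H$ be the intersection complex of $L(\Delta_H)$ on $U_R\times(\PP^1)^Z$ over $\overline\FF_q$, shifted to lie generically in degree $0$. Let $\sH^j(H)$ be the generic stalk of its $j$th direct image on $U_R$. This representation over $R$ is semisimple by the decomposition theorem, and it is zero for $j<0$. An edge between two roots only twists it by the corresponding quadratic character.

We write $\vc$ for the minimum size of a vertex cover, and $H[S]$ for an induced subgraph.

\begin{definition}[Level classes]
Let $\sC_m(R)$ be the set of constituents of the representations $\sH^j(H)$, over all $j$ and all $H$ with roots $R$ such that
\[
j+2\vc(H[R])\le m.
\]
For $v\in R$, define $\sC^v_m(R)$ in the same way, with $H[R\setminus\{v\}]$ in place of $H[R]$.
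\end{definition}

These classes increase with $m$, are empty for $m<0$, and satisfy
\begin{equation}\label{eq:incl}
\sC_m(R)\subseteq\sC_m^v(R)\subseteq\sC_{m+2}(R).
\end{equation}
The trivial representation lies in $\sC_0(R)$. The class $\sC^v_m(R)$ is preserved by twisting with $L(x_v-x_r)$.

\begin{proposition}[Products]\label{prop:tensor}
If $W\in\sC_m(R)$ and $W'\in\sC_{m'}(R)$, then the constituents of $W\otimes W'$ lie in $\sC_{m+m'}(R)$. The same holds for the classes $\sC^v$.
\end{proposition}

\begin{proof}
Glue the two graphs along $R$, adding the edges inside $R$ modulo $2$. Apply the K\"unneth formula for intersection cohomology and the subadditivity of $\vc$.
\end{proof}

\begin{proposition}[Middle cohomology]\label{prop:par}
If $W\in\sC^v_m(R\cup\{v\})$, then the constituents of $H^1_{\rm par}(W)$ lie in $\sC_{m+1}(R)$.
\end{proposition}

\begin{proof}
Let $W$ occur in $\sH^j(H)$, where $j+2\vc(H[R])\le m$. Let $H'$ be $H$ with $v$ declared internal. By the decomposition theorem, the direct image of $\sI_{H'}$ on $U_R\times\PP^1$ has as a summand the intersection complex of $W$, placed generically in degree $j$. Over the generic point of $U_R$, this summand is the middle extension of $W$ placed in degree $j$. Hence $H^1_{\rm par}(W)$ is a summand of $\sH^{j+1}(H')$.
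\end{proof}

The next statement is the key step. Part (c) says that removing the ramification along an edge costs two levels.

\begin{proposition}[Specialization]\label{prop:special}
Let $W\in\sC^v_m(R\cup\{v\})$ and $r\in R$.
\begin{enumerate}
\item[(a)] The constituents of $W^{I_\infty}$ lie in $\sC_m(R)$.
\item[(b)] The constituents of $W^{I_r}$ lie in $\sC^r_m(R)$.
\item[(c)] Suppose that $W=W_0\otimes L\big(\prod_{u\in J}(x_v-x_u)\big)$, where $W_0\in\sC_m(R\cup\{v\})$ and $r\in J\subseteq R$. Then the constituents of $W^{I_r}$ lie in $\sC^r_{m-2}(R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For now allow $r=\infty$. Let $W$ occur in $\sH^j(H)$, where $H$ has roots $R\cup\{v\}$ and internal vertices $Z$. Let $\sI$ be the intersection complex of $L(\Delta_H)$ on $U_R\times(\PP^1)^{\{v\}\cup Z}$, normalized as before. Take nearby cycles along $t=x_v-x_r$, or along $t=1/x_v$ if $r=\infty$. Inertia invariants are contained in the unipotent nearby cycles, and $\Psi$ commutes with proper direct images. So $W^{I_r}$ embeds in the generic stalk of the $j$th direct image of $\Psi\sI$ on $U_R$.

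\medskip\noindent\emph{The simple constituents of $\Psi\sI$.}
For $S\subseteq Z$, let
\[
Y_S=\{x_u=x_r\text{ for all }u\in S\cup\{v\}\}\cong U_R\times(\PP^1)^{Z\setminus S},
\]
and let $Y_S^\circ$ be its open subset where $x_u\ne x_r$ for all $u\in Z\setminus S$. The sets $Y_S^\circ$ partition $\{t=0\}$. Define a graph $H_S$ with roots $R$ as follows. If $r\in R$, merge $S\cup\{v\}$ into $r$, discard loops, and reduce edge multiplicities modulo $2$. If $r=\infty$, delete $S\cup\{v\}$. We claim that the shifted perverse sheaf $\Psi\sI$ is an iterated extension of complexes $\sI_{H_S}[-|S|]$ supported on the sets $Y_S$.

For $u\in S\cup\{v\}$, put $\xi_u=x_u-x_r$, or $\xi_u=1/x_u$ if $r=\infty$. Thus $\xi_v=t$. These coordinates identify a neighborhood of $Y_S^\circ$ with an open subset of $\Aff^{S\cup\{v\}}\times Y_S$. For a vertex $u'\notin S\cup\{v,r\}$ we have, in the two cases,
\[
x_u-x_{u'}=(x_r-x_{u'})\Big(1+\frac{\xi_u}{x_r-x_{u'}}\Big),\qquad x_u-x_{u'}=\xi_u^{-1}(1-\xi_ux_{u'}).
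\]
In each case the last factor is a unit near $Y_S^\circ$ and equals $1$ on it. So, up to squares, $\Delta_H$ is the product of such a unit $\eta$, of $\Delta_{H_S}$, and of a product $\Delta'_S$ of linear forms in the $\xi_u$. Let $\sI'_S$ be the intersection complex of $L(\Delta_S')$ on $\Aff^{S\cup\{v\}}$. Near $Y_S^\circ$ we obtain
\begin{equation}\label{eq:local}
\Psi\sI\cong L(\eta)\otimes\big(\Psi\sI'_S\boxtimes\sI_{H_S}\big).
\end{equation}

Now take a simple constituent of $\Psi\sI$. The generic point of its support lies in some $Y_S^\circ$. The complex $\sI_{H_S}$ is simple with full support, and external products of simple perverse sheaves are simple. So in \eqref{eq:local} our constituent comes from a constituent of $\Psi\sI'_S$ supported at the origin. It is therefore the intersection complex of $L(\Delta_{H_S})$ on $Y_S$. The shift is $-|S|$ because $Y_S$ has codimension $|S|$ in $\{t=0\}$. This proves the claim.

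It follows that each constituent of $W^{I_r}$ occurs in
\begin{equation}\label{eq:occurs}
\sH^{j-|S|}(H_S)\qquad\text{for some $S\subseteq Z$ with }\Psi\sI_S'\ne0 .
\end{equation}
If $r=\infty$ then $H_S[R]=H[R]$. If $r\in R$ then $H_S[R\setminus\{r\}]=H[R\setminus\{r\}]$. Choosing $H$ with $j+2\vc(H[R])\le m$ proves (a) and (b).

\medskip\noindent\emph{Proof of (c).}
Let $W_0$ occur in $\sH^j(H_0)$, where $j+2\vc(H_0[R\cup\{v\}])\le m$. Take $H$ to be $H_0$ with the edges from $v$ to $J$ toggled. If $vr\in E(H_0)$, then
\[
\vc(H[R\setminus\{r\}])\le\vc(H_0[R\cup\{v\}])-1,
\]
and \eqref{eq:occurs} gives the result.

Otherwise $vr\in E(H)$, and it suffices to show that $\Psi\sI'_S=0$ for $|S|\le1$. If $S=\varnothing$, then $\Delta'_S=t$. If $S=\{u\}$, then $\Delta'_S=t\,\xi_u^a(\xi_u-t)^b$ with $a,b\in\{0,1\}$. Unless $a=b=1$, the divisor $\{\Delta_S'=0\}$ has normal crossings, and the monodromy around each component is $-1$. If $a=b=1$, the same holds after blowing up the origin, because $\Delta'_S$ vanishes to the odd order $3$ along the exceptional curve.

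So in every case the extension by zero of $L(\Delta'_S)$ from $\{\Delta'_S\ne0\}$ agrees with its derived direct image, and both equal $\sI_S'$. In particular $\sI'_S$ is the derived direct image of its restriction to $\{t\ne0\}$, and it vanishes on $\{t=0\}$. Hence $\Psi\sI'_S=0$.
\end{proof}

\subsection{Summation Along a Depth-First Search Forest}

Let $H$ be a rooted graph on $n$ vertices with $c(H)=0$. In each component of $H[Z]$, choose a \emph{top} vertex adjacent to a root, and take a depth-first search tree starting from it. Every edge of $H[Z]$ then joins a vertex to one of its ancestors.

For $v\in Z$, let $R_v$ consist of $R$ and the proper ancestors of $v$. Let $n_v$ be the number of descendants of $v$, counting $v$ itself. Let $v^+$ be the parent of $v$, or a root adjacent to $v$ if $v$ is a top vertex. In both cases $v^+\in R_v$ is a neighbor of $v$. Define functions on $U_{R_v}(\FF_q)$ recursively by
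\begin{equation}\label{eq:rec}
F_v(x)=\frac1q\sum_{x_v\notin x(R_v)}\ \prod_{\substack{r\in R_v\\ vr\in E(H)}}\chi(x_v-x_r)\prod_{u\text{ child of }v}F_u(x,x_v).
\end{equation}

\begin{proposition}\label{prop:dfs}
The function $F_v$ is a signed sum of trace functions of irreducible admissible sheaves, pure of integer weights, with total rank at most $n^{n_v}$. If one of these sheaves has weight $-s$, then the constituents of its generic stalk lie in
\[
\sC_{2s-n_v}(R_v)\ \cup\ \sC^{v^+}_{2s-n_v-1}(R_v).
\]
Consequently $|F_v(x)|\le(n\theta)^{n_v}$ for every $x$.
\end{proposition}

\begin{proof}
The classes are empty for negative indices. So the first two assertions give $s\ge n_v/2$, and the bound on $F_v$ follows. We prove them by induction from the leaves.

Each child $u$ of $v$ has $R_u=R_v\cup\{v\}$ and $u^+=v$. Hence $\prod_uF_u$ is a signed sum of trace functions of irreducible pure admissible sheaves, of total rank at most $n^{n_v-1}$. If $v$ is a leaf, we take just the constant sheaf. Let $\sW_0$ be one of these sheaves, of weight $-s$, and put $m=2s-(n_v-1)$. By induction, \eqref{eq:incl}, and Proposition~\ref{prop:tensor}, its generic stalk is a direct sum of representations $W_0$, each of which satisfies
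\[
\text{(i) }\ W_0\in\sC_m(R_v\cup\{v\})\qquad\text{or}\qquad\text{(ii) }\ W_0\in\sC^v_{m-1}(R_v\cup\{v\}).
\]
Let $\sW$ and $W$ be the twists of $\sW_0$ and $W_0$ by the characters in \eqref{eq:rec}. Then $W\in\sC^v_m$ in both cases, and $W\in\sC^v_{m-1}$ in case (ii).

Apply Proposition~\ref{prop:one} to $\sW$. The total rank grows by a factor of at most $|R_v|+1\le n$. For a resulting sheaf of weight $-s-e$, we must show that its generic constituents lie in $\sC_{m'}\cup\sC^{v^+}_{m'-1}$, where
\[
m'=2(s+e)-n_v=m+2e-1.
\]
\begin{itemize}
\item If $e=0$, then $m'=m-1$. The constituents occur in some $W^\Gamma$, which is contained in both $W^{I_{v^+}}$ and $W^{I_\infty}$. In case (i), Proposition~\ref{prop:special}(c) with $r=v^+$ places them in $\sC^{v^+}_{m-2}$. In case (ii), Proposition~\ref{prop:special}(a) places them in $\sC_{m-1}$.
\item If $e=1$, then $m'=m+1$, and Proposition~\ref{prop:par} places them in $\sC_{m+1}$.
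\item If $e\ge2$, then $m'\ge m+3$. Parts (a) and (b) of Proposition~\ref{prop:special}, with \eqref{eq:incl}, place them in $\sC_{m+2}$.\qedhere
\end{itemize}
\end{proof}

\subsection{Final Steps}

\begin{proof}[Proof of Theorem~\ref{thm:rooted}]
We use induction on $|Z|$; the case $Z=\varnothing$ is trivial. If $c(H)>0$, declare one vertex in each rootless component to be a root, and call the result $H'$. Then $|t_H(x)|\le\max_{x'}|t_{H'}(x')|$. The graph $H'$ has $|Z|-c(H)$ internal vertices and $c(H')=0$, so the induction hypothesis gives the bound.

Now suppose $c(H)=0$. The product of the $F_v$ over the top vertices is a normalized sum over the maps $\varphi$ extending $x$ with $\varphi(v)\notin\varphi(R_v)$ for all $v\in Z$. Therefore
\begin{equation}\label{eq:tree}
\prod_{v\text{ top}}F_v(x)=\sum_\pi q^{-\iota(\pi)}\,t_{H/\pi}(x),
\end{equation}
where $\pi$ ranges over the partitions in which roots are singletons and no vertex shares a block with a proper ancestor.

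For these partitions,
\begin{equation}\label{eq:ciota}
c(H/\pi)\le\iota(\pi).
\end{equation}
Indeed, let $\{u\}$ be an internal singleton block. Every neighbor of $u$ is a root, an ancestor of $u$, or a descendant of $u$. So $u^+$ is the only neighbor of $u$ in the block of $u^+$, and the edge $uu^+$ survives in $H/\pi$. Following such edges, we reach either a root or a block that is not a singleton. There are at most $\iota(\pi)$ blocks of the latter kind, which proves \eqref{eq:ciota}.

At most $(n^2/2)^\iota$ partitions have $\iota(\pi)=\iota$. By Proposition~\ref{prop:dfs}, \eqref{eq:tree}, \eqref{eq:ciota}, and the induction hypothesis,
\[
|t_H(x)|\le(n\theta)^{|Z|}+\sum_{\iota\ge1}\Big(\frac{n^2}2\Big)^{\iota}\theta^{4\iota}(2n^2)^{|Z|-\iota}\,\theta^{|Z|-2\iota}
\le\Big(\frac12+\frac13\Big)(2n^2\theta)^{|Z|}.\qedhere
\]
\end{proof}

\section{Optimality of the Character Sum Estimate}\label{sec:opt}

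Let $H_m$ consist of $m$ copies of $K_5$ that share one vertex, which is the only root. It has $4m$ internal vertices, so Theorem~\ref{thm:rooted} gives $t_{H_m}=O_m(q^{-m})$. By translation invariance, $t_{H_m}$ does not depend on the value of the root.

\begin{proposition}
Let $q=p=a^2+b^2$ be a prime, with $p\equiv1\pmod4$ and $a$ odd. Then
\[
t_{H_m}=\Big(\frac{4a^2-2p}{p^2}\Big)^m+O_m\big(p^{-m-1/2}\big).
\]
In particular, for each $m$ we have $|t_{H_m}|\ge\frac12p^{-m}$ for a positive proportion of these primes.
\end{proposition}

\begin{proof}
Place the root of $H_1$ at $0$ and invert the other four variables. The summand becomes $\prod_{1\le i<j\le4}\chi(x_i-x_j)$, summed over distinct nonzero $x_i$. This summand is invariant under affine maps, and exactly $p-4$ translates of each tuple avoid $0$. Hence
\[
p^4\,t_{H_1}=(p-4)(p-1)\sum_{y,z\in\FF_p}\chi\big(yz(1-y)(1-z)(y-z)\big).
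\]
The last sum equals $4a^2-2p$, by the evaluation of Evans, Pulham, and Sheehan \cite{EPS}.

Next, $t_{H_1}^m=\sum_\pi p^{-\iota(\pi)}t_{H_m/\pi}$, where $\pi$ merges only internal vertices of different copies. These partitions satisfy \eqref{eq:ciota}. By Theorem~\ref{thm:rooted}, each term with $\iota(\pi)\ge1$ is therefore $O_m(\theta^{4m+2})$. This proves the formula. By Hecke's equidistribution theorem for the arguments of Gaussian primes \cite{Hec}, $|4a^2-2p|\ge p$ for a positive proportion of the primes $p\equiv1\pmod4$.
\end{proof}

So the exponents in Theorems~\ref{thm:count} and~\ref{thm:rooted} are attained for arbitrarily large graphs. If we took $\rho q=p^{1/4+\varepsilon}$ in \eqref{eq:moments}, then for these primes the quantity $(\rho q)^{4m}t_{H_m}$ would have order $p^{4m\varepsilon}$, and it would grow with $m$. Estimating the terms of \eqref{eq:moments} one at a time therefore stops at the exponent $1/4$. This limits our argument but gives no upper bound on the SOS value. We leave open whether $\SOS_{2d}(G_p)=p^{1/2-o(1)}$ for every fixed $d$.

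\end{document}
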